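\documentclass[11pt,a4paper]{article}
\usepackage[T1]{fontenc}
\usepackage{lmodern,amsmath,amssymb,amsthm,mathtools,microtype,enumitem,xcolor}
\usepackage[margin=28mm]{geometry}
\usepackage[colorlinks=true,linkcolor=blue!45!black,citecolor=blue!45!black,urlcolor=blue!45!black]{hyperref}
\numberwithin{equation}{section}
\newtheorem{theorem}{Theorem}[section]
\newtheorem{proposition}[theorem]{Proposition}
\newtheorem{lemma}[theorem]{Lemma}
\newtheorem{corollary}[theorem]{Corollary}
\theoremstyle{definition}\newtheorem{example}[theorem]{Example}
\theoremstyle{remark}\newtheorem{remark}[theorem]{Remark}
\DeclareMathOperator{\silp}{silp}\DeclareMathOperator{\spli}{spli}\DeclareMathOperator{\sfli}{sfli}
\DeclareMathOperator{\FPD}{FPD}\DeclareMathOperator{\asdim}{asdim}
\DeclareMathOperator{\pd}{pd}\DeclareMathOperator{\id}{id}\DeclareMathOperator{\fd}{fd}
\DeclareMathOperator{\Tor}{Tor}\DeclareMathOperator{\Hom}{Hom}\DeclareMathOperator{\st}{st}
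\newcommand{\Z}{\mathbb Z}\newcommand{\Q}{\mathbb Q}\newcommand{\Fp}{\mathbb F_p}
\newcommand{\M}{\mathcal M}\newcommand{\eps}{\varepsilon}
\newcommand{\LHF}{\mathbf{LH}\mathfrak F}
\setlist[enumerate]{label=\textup{(\roman*)},leftmargin=2em}
\title{Torsion groups of asymptotic dimension one\\ and the finiteness of silp and spli}
\author{Claude}
\date{Autonomous unpublished manuscript}
\begin{document}\maketitle

\begin{abstract}
Let $p$ be a prime. We construct an infinite, finitely generated, residually finite $p$-group $G$ of asymptotic dimension one. For every ring $R$, passing from $R$ to $RG$ raises $\silp$ and $\spli$ by at most two. Nevertheless, $G$ fixes a point in every finite-dimensional contractible $G$-CW-complex.
\end{abstract}

\section{Introduction}
For a ring $A$, write $\silp(A)$ for the supremum of the injective dimensions of the projective left $A$-modules, and $\spli(A)$ for the supremum of the projective dimensions of the injective ones. Replacing projective dimension by flat dimension in the second definition gives $\sfli(A)$. The first two invariants go back to Gedrich and Gruenberg \cite{GG}, who needed their finiteness for group rings in order to construct complete cohomology.

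Much is known about the equality of these two invariants. It fails for general rings, by an example of Chen and Ding \cite{CD}. It holds for $\Z G$ by Emmanouil \cite{Emm}, and for group rings over commutative $\aleph_0$-Noetherian rings by Dalezios and Emmanouil \cite{DE}. Zhang and Dai \cite[Theorem 1.1]{ZD} proved that
\begin{equation}\label{intro-ZD}
\silp(R)=\spli(R)\quad\Longrightarrow\quad\silp(RG)=\spli(RG)
\end{equation}
for all rings $R$ and all groups $G$. As they point out, \eqref{intro-ZD} leaves open when the common value is finite.

The classical source of finiteness is an action of $G$ with finite stabilizers on a finite-dimensional contractible complex; see Cornick and Kropholler \cite{CK}. Kropholler's class $\LHF$ is built from the finite groups by iterating actions on such complexes \cite{Kro}. Inside this class, Kropholler and Mislin \cite{KM} used homological finiteness conditions to produce finite-dimensional models for the classifying space $\underline EG$ for proper actions. Talelli \cite{Tal} conjectured that, for every group,
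\begin{equation}\label{intro-Tal}
\silp(\Z G)<\infty\quad\Longleftrightarrow\quad
G\text{ has a finite-dimensional model for }\underline EG;
\end{equation}
see also \cite{BDT}, and \cite{EGR,GP} for recent work. At the opposite extreme from the right-hand side of \eqref{intro-Tal} are the infinite groups which fix a point whenever they act on a finite-dimensional contractible complex. Such groups were constructed in \cite{ABJLMS}.

There is a second geometric notion of dimension, which involves no action. It is Gromov's asymptotic dimension $\asdim G$ \cite{Gro,BD}; for its relation to cohomological dimension see Margolis \cite{Mar}. A finitely generated group has asymptotic dimension zero exactly when it is finite. A finitely presented group of asymptotic dimension one is virtually free \cite{FW,Gen}. The lamplighter group shows that finite presentation is needed here, but it still acts on a tree without a fixed point. For torsion groups it is a familiar question whether
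\begin{equation}\label{intro-Burnside}
G\text{ finitely generated and torsion},\quad\asdim G<\infty
\quad\Longrightarrow\quad G\text{ finite}.
\end{equation}
For instance, the first Grigorchuk group has infinite asymptotic dimension \cite{Smith}. We know of no earlier counterexample to \eqref{intro-Burnside} in any dimension.

We show that \eqref{intro-Burnside} fails already in dimension one. The same example shows that large-scale geometry alone can make $\silp$ and $\spli$ finite.

\begin{theorem}\label{intro-main}
For every prime $p$ there is an infinite residually finite $p$-group $G$, generated by three elements of order $p$, with the following properties.
\begin{enumerate}
\item $\asdim G=1$.
\item For every ring $R$,
\[
\silp(RG)\leq\silp(R)+2,\quad\spli(RG)\leq\spli(R)+2,\quad\sfli(RG)\leq\sfli(R)+1.
\]
\item Every finite-dimensional $\Fp$-acyclic $G$-CW-complex has a $G$-fixed point.
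\end{enumerate}
\end{theorem}

In particular \eqref{intro-Tal} is false, and neither $\asdim G=1$ nor $\silp(\Z G)<\infty$ places a group in $\LHF$. Exact values are computed in Section~\ref{sec-values}.

The group is the limit of a sequence of subgroups of finite extensions of graph products. One step of the construction makes all proper special subgroups of a graph product finite, and lands in a finite extension of a larger graph product. Several ideas behind it are borrowed. The model for making the sides of a wall finite while creating new walls is the filling theory of Wise \cite{Wise} and of Agol, Groves and Manning \cite{Agol}. Passing to a deep finite quotient and turning cosets into cliques resembles Osajda's thickening \cite{Osa}. Residually finite torsion groups obtained as limits, and groups with many finite subgroups of few generators, appear in work of Golod \cite{Golod}, Olshanskii and Osin \cite{OO}, and Ershov and Jaikin-Zapirain \cite{EJZ}. None of these results is used in the proof, which is elementary. The deduction of (iii) from Smith theory and a Helly argument is taken from \cite{ABJLMS}.

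Rings have an identity and modules are left modules. A $p$-group is a group in which every element has order a power of $p$. In a $G$-CW-complex, the stabilizer of a cell fixes the cell pointwise. An $\Fp$-acyclic complex is nonempty by definition. Unadorned tensor products are over $\Z$.

\section{Preliminaries and admissible systems}
Give a finitely generated group $G$ a left-invariant word metric, and suppose its elements are coloured. For $s\geq1$, two elements lie in the same \emph{$s$-component} if they are joined by a sequence of elements of one colour with consecutive distances at most $s$. One has $\asdim G\leq d$ if, for every $s$, there is a colouring with $d+1$ colours whose $s$-components have uniformly bounded diameter \cite{BD}.

We write $\FPD(A)$ for the supremum of the finite projective dimensions of $A$-modules. The following standard results will be used.

\begin{proposition}\label{facts}\leavevmode
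\begin{enumerate}
\item For every ring $A$ one has $\FPD(A)\leq\silp(A)$. If $\silp(A)$ and $\spli(A)$ are both finite, then they coincide.
\item A flat module over a countable ring has projective dimension at most one.
\item If $H$ is a finite $p$-group and $X$ is a finite-dimensional $\Fp$-acyclic $H$-CW-complex, then $X^H$ is $\Fp$-acyclic.
\item An infinite finitely generated torsion group has one end.
\end{enumerate}
\end{proposition}
For (i) see \cite{GG} and \cite[Proposition 2.1]{ZD}, and for (ii) see \cite{GJ}. Part (iii) is Smith's theorem \cite[Section VII.10]{Brown}, and (iv) follows from Stallings' theorem on ends \cite{Sta}.

Fix a prime $p$. For a finite simple graph $\Gamma$ with vertex set $V$, put
\[
W=W(\Gamma)=\langle\,V\mid v^p=1\ (v\in V),\ \ uv=vu\ (u,v\text{ adjacent})\,\rangle.
\]
For $T\subseteq V$, the \emph{special subgroup} $W_T$ is the subgroup generated by $T$. It is finite if $T$ is a clique. The set $\st(v)$ consists of $v$ and its neighbours. Let $\eps_v:W\to\Fp$ be the homomorphism sending $v$ to $1$ and all other vertices to $0$.

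Two vertices are \emph{opposite} if they are distinct and not adjacent. A \emph{walk} is a finite sequence of vertices in which consecutive terms are opposite. The graph is \emph{irreducible} if any two vertices are joined by a walk.

Let $F$ be the free group on three generators. A \emph{system} $(\Gamma,Q,\rho)$ consists of a finite simple graph $\Gamma$, a finite $p$-group $Q$ acting on $\Gamma$, and a homomorphism
\[
\rho:F\longrightarrow W\rtimes Q,\qquad\rho(f)=w(f)\,\bar f\quad(w(f)\in W,\ \bar f\in Q).
\]
We require that $f\mapsto\bar f$ be surjective, and that $w(f)\in V\cup\{1\}$ for each of the three generators. Note that
\begin{equation}\label{cocycle}
w(f_1f_2)=w(f_1)\cdot\bar f_1\bigl(w(f_2)\bigr).
\end{equation}
Set
\[
N=\{f\in F:\bar f=1\},\qquad E_T=\{f\in F:w(f)\in W_T\}\quad(T\subseteq V).
\]
The subgroup $N$ has finite index in $F$, so it is finitely generated. Since $\rho(N)\subseteq W$, each $\eps_v$ gives a homomorphism $N\to\Fp$, which we denote by the same symbol.

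For $r\geq2$, the system is \emph{$r$-admissible} if the following conditions hold.
\begin{enumerate}[label=\textup{(A\arabic*)},leftmargin=3em]
\item $\Gamma$ is irreducible.
\item $\eps_v$ is nonzero on $N$ for every $v\in V$.
\item There are a vertex $o$ and vertices $u_1,\ldots,u_r$ opposite to $o$ such that $\eps_{u_1},\ldots,\eps_{u_r}$ are linearly independent in $\Hom(N,\Fp)$.
\end{enumerate}
In this case $|V|\geq r+1\geq3$, and every $\st(v)$ is a proper subset of $V$.

\begin{example}\label{initial}
Let $\Gamma$ have three vertices and no edges, let $Q=1$, and let $\rho$ send the generators of $F$ to the three vertices. This system is $2$-admissible.
\end{example}

\section{The algebra of walks}\label{sec-walks}
In this section and the next, $(\Gamma,Q,\rho)$ is a fixed $r$-admissible system. Consider the graded algebra
\[
\M=\Fp\langle X_v:v\in V\rangle\big/\bigl(X_uX_v:u\in\st(v)\bigr).
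\]
It has a basis consisting of the monomials $X_m=X_{v_1}\cdots X_{v_l}$, where $m=v_1\cdots v_l$ runs through the walks, the empty walk included. The elements $1+X_v$ satisfy the defining relations of $W$. We obtain a Magnus homomorphism
\[
\mu:W\longrightarrow\M^\times,\qquad\mu(v)=1+X_v.
\]
For $D\geq1$, let $\pi_D$ be the reduction of $\mu$ modulo $\M_{>D}$. Its image is a finite $p$-group.

For $g\in N$ write $[g]=\mu\rho(g)$. The element $[g]-1$ has no constant term, and its linear part is $\sum_v\eps_v(g)X_v$. Hence, for $g_1,\ldots,g_l\in N$ and a walk $m=v_1\cdots v_l$,
\begin{equation}\label{coefficient}
\text{the coefficient of }X_m\text{ in }([g_1]-1)\cdots([g_l]-1)\text{ is }\prod_{i=1}^l\eps_{v_i}(g_i).
\end{equation}
Using (A2), choose $h_v\in N$ with $\eps_v(h_v)=1$ for each $v\in V$.

\begin{lemma}\label{long}
For every $c\geq1$ there is $g\in N$ such that, for all sufficiently large $D$ and all proper subsets $T_1,\ldots,T_c$ of $V$,
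\[
\pi_D\rho(g)\notin\pi_D(W_{T_1})\cdots\pi_D(W_{T_c}).
\]
\end{lemma}
\begin{proof}
By (A1) there is a walk $m=v_1\cdots v_l$ which is a concatenation $m_1\cdots m_c$ of segments, each containing every vertex. By \eqref{coefficient}, $X_m$ has coefficient $1$ in $([h_{v_1}]-1)\cdots([h_{v_l}]-1)$. This product is a linear combination of elements $[g]$ with $g\in N$. So $X_m$ has nonzero coefficient in one such $[g]$.

The elements of $\mu(W_{T_1})\cdots\mu(W_{T_c})$ involve only walks $m_1'\cdots m_c'$ in which the possibly empty segment $m_i'$ has all its terms in $T_i$. The walk $m$ is not of this form. Indeed, $m_i'$ cannot contain $m_i$, so induction on $i$ would show that $m_1'\cdots m_i'$ is strictly shorter than $m_1\cdots m_i$, which is absurd for $i=c$. Thus $g$ has the required property for all $D\geq l$.
\end{proof}

The space $\M_{\geq1}/\M_{>D+1}$ is a left module over $\M/\M_{>D}$.

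\begin{lemma}\label{growth}
Let $D\geq|V|$, and let $y\in\M_{\geq1}/\M_{>D+1}$ have linear part $X_v$ for some $v\in V$. Then the elements $[g]y$, $g\in N$, span a space of dimension at least $r^{\lfloor(D-|V|)/2\rfloor}$.
\end{lemma}
\begin{proof}
Take $o,u_1,\ldots,u_r$ as in (A3), and choose $g_1,\ldots,g_r\in N$ with $\eps_{u_j}(g_i)=\delta_{ij}$. Choose a walk $t_0\cdots t_e$ from $t_0=o$ to $t_e=v$ with $e<|V|$. Put $l=\lfloor(D-|V|)/2\rfloor$. For $\mathbf i\in\{1,\ldots,r\}^l$, the ordered product
\[
z_{\mathbf i}=\prod_{a=1}^l\Bigl(([h_o]-1)([g_{i_a}]-1)\Bigr)\cdot\prod_{b=0}^{e-1}([h_{t_b}]-1)\cdot y
\]
lies in the span. For $\mathbf j\in\{1,\ldots,r\}^l$, the sequence
\[
o\,u_{j_1}\,o\,u_{j_2}\cdots o\,u_{j_l}\,t_0\cdots t_e
\]
is a walk of length $2l+e+1\leq D$. As in \eqref{coefficient}, its coefficient in $z_{\mathbf i}$ is $1$ if $\mathbf i=\mathbf j$ and $0$ otherwise. The $r^l$ elements $z_{\mathbf i}$ are therefore linearly independent.
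\end{proof}

For $j\geq1$ put
\[
N^{(j)}=\{g\in N:[g]-1\in\M_{\geq j}\}.
\]
These are normal subgroups of $N=N^{(1)}$. Taking the component of degree $j$ embeds $N^{(j)}/N^{(j+1)}$ in the additive group $\M_j$. Let $d_j$ be the $\Fp$-dimension of this quotient. The next proof is the counting argument of Jennings \cite{Jen}.

\begin{lemma}\label{unbounded}
The sequence $(d_j)$ is unbounded.
\end{lemma}
\begin{proof}
Choose $g_{j,1},\ldots,g_{j,d_j}\in N^{(j)}$ representing a basis of $N^{(j)}/N^{(j+1)}$. Modulo $N^{(D+1)}$, every element of $N$ is an ordered product of nonnegative powers of the $g_{j,i}$ with $j\leq D$. Expand each power of $[g_{j,i}]$ in powers of $[g_{j,i}]-1\in\M_{\geq j}$. This shows that the span of $\pi_D\rho(N)$ in $\M/\M_{>D}$ is spanned by the ordered products
\[
\prod_{j,i}([g_{j,i}]-1)^{e_{j,i}},\qquad e_{j,i}\geq0,\quad\sum_{j,i}j\,e_{j,i}\leq D.
\]
For $0<t<1$, there are at most $t^{-D}\prod_{j\geq1}(1-t^j)^{-d_j}$ such products. Lemma~\ref{growth}, with $y=X_o$, gives
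\[
r^{\lfloor(D-|V|)/2\rfloor}\leq t^{-D}\prod_{j\geq1}(1-t^j)^{-d_j}\qquad(D\geq|V|).
\]
If $(d_j)$ were bounded, the infinite product would converge. For $r^{-1/2}<t<1$ the inequality would then fail for large $D$.
\end{proof}

\section{Making the proper special subgroups finite}
Let $D\geq1$, and write
\[
\pi=\pi_D,\qquad P=\pi(W),\qquad P_T=\pi(W_T),\qquad P_v=P_{\st(v)}.
\]
The group $Q$ acts on $\M$ by permuting the variables, hence on $P$, and $\pi$ is $Q$-equivariant. Define a finite set
\[
\widetilde V=\{(aP_v,v):a\in P,\ v\in V\}.
\]
For $a\in P$ and a proper subset $T\subsetneq V$, the corresponding \emph{block} is
\[
\beta(a,T)=\{(abP_v,v):b\in P_T,\ v\in T\}.
\]
Let $\widetilde\Gamma$ be the graph on $\widetilde V$ in which two distinct vertices are adjacent if they lie in a common block. Put $\widetilde W=W(\widetilde\Gamma)$. The group $P\rtimes Q$ acts on $\widetilde V$ by
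\[
b(aP_v,v)=(baP_v,v),\qquad q(aP_v,v)=(q(a)P_{qv},qv)\qquad(b\in P,\ q\in Q).
\]
It permutes the blocks, so it acts on $\widetilde\Gamma$. Directly from the definition,
\begin{equation}\label{adjacent}
(aP_u,u),\ (a'P_v,v)\text{ equal or adjacent}
\ \Longrightarrow\
a^{-1}a'\in P_uP_TP_v\text{ for some }T\subsetneq V.
\end{equation}

Since $(1+X_u)X_v=X_v$ for $u\in\st(v)$, there is a well-defined $P$-equivariant map
\[
\kappa:\widetilde V\longrightarrow\M_{\geq1}/\M_{>D+1},\qquad\kappa(aP_v,v)=aX_v.
\]

\begin{lemma}\label{phi}
Put $x_v=(P_v,v)$. There is a homomorphism
\[
\varphi:W\rtimes Q\longrightarrow\widetilde W\rtimes(P\rtimes Q)
\]
which is the identity on $Q$ and sends $v\in V$ to $x_v\,\pi(v)$. For $g\in W$ write $\varphi(g)=\widetilde g\,\pi(g)$ with $\widetilde g\in\widetilde W$. Then:
\begin{enumerate}
\item if $g\in W_T$ with $T\subsetneq V$, then $\widetilde g$ lies in the finite group $\widetilde W_{\beta(1,T)}$;
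\item for every $g\in W$,
\begin{equation}\label{fox}
\mu(g)-1\equiv\sum_{x\in\widetilde V}\eps_x(\widetilde g)\,\kappa(x)\pmod{\M_{>D+1}}.
\end{equation}
\end{enumerate}
\end{lemma}
\begin{proof}
If $u\in\st(v)$, then $\pi(u)\in P_v$ fixes the vertex $x_v$, and so commutes with it in the semidirect product. In particular $(x_v\pi(v))^p=1$. Suppose $u$ and $v$ are adjacent. The set $\{u,v\}$ is proper because $|V|\geq3$, and $x_u,x_v\in\beta(1,\{u,v\})$. Thus $x_u,x_v,\pi(u),\pi(v)$ commute pairwise. This defines $\varphi$ on $W$. It extends to $W\rtimes Q$ because $q\,x_v\pi(v)\,q^{-1}=x_{qv}\pi(qv)$.

The vertices have finite order in $W$, so every $g\in W$ is a positive word $v_1\cdots v_l$. If $g\in W_T$, the letters can be taken in $T$. Multiplying out gives
\begin{equation}\label{letters}
\widetilde g=y_1\cdots y_l,\qquad y_i=\bigl(\pi(v_1\cdots v_{i-1})P_{v_i},\,v_i\bigr).
\end{equation}
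When all $v_i$ lie in $T$, all $y_i$ lie in the clique $\beta(1,T)$. This proves (i). Part (ii) follows from \eqref{letters} and the identity
\[
\mu(g)-1=\sum_{i=1}^l\mu(v_1\cdots v_{i-1})X_{v_i},
\]
which is the telescoping formula of the Fox calculus.
\end{proof}

We now discard the vertices of $\widetilde\Gamma$ which would violate (A2), and show that for a suitable $D$ what remains is again admissible. Symbols with a prime refer to the new system.

\begin{proposition}\label{step}
Let $(\Gamma,Q,\rho)$ be $r$-admissible, and let $k\geq1$ satisfy $k^2<r$. Let $\mathcal U$ be a finite set of subgroups of $N$, each generated by at most $k$ elements. For every $r'\geq2$ there is an $r'$-admissible system $(\Gamma',Q',\rho')$ such that:
\begin{enumerate}
\item $\ker\rho\subseteq\ker\rho'$, and $N'$ is a proper subgroup of $N$;
\item for every $T\subsetneq V$, the set $\rho'(E_T)$ is finite, and $E_T\subseteq E'_C$ for some clique $C$ of $\Gamma'$;
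\item every $U\in\mathcal U$ is contained in $E'_{T'}$ for some $T'\subsetneq V'$.
\end{enumerate}
\end{proposition}
\begin{proof}
We begin with the choices which do not depend on $D$. Fix a finite symmetric generating set of $N$. For each $U\in\mathcal U$ fix a symmetric generating set with at most $2k$ elements. Choose $L\geq1$ such that $\rho$ sends all of these generators to positive words of length at most $L$. Let $g\in N$ be given by Lemma~\ref{long} for $c=2L+5$.

For all sufficiently large $D\geq|V|$, the conclusion of that lemma holds for $g$, and also
\begin{equation}\label{count}
2kL(D+1)k^D<r^{\lfloor(D-|V|)/2\rfloor},
\end{equation}
because $k^2<r$. By Lemma~\ref{unbounded} we can fix such a $D$ with
\begin{equation}\label{rank}
d_{D+1}\geq2r'.
\end{equation}

Let $Q'$ be the image of $F$ in $P\rtimes Q$, so that $\varphi\rho$ maps $F$ to $\widetilde W\rtimes Q'$. It is a finite $p$-group, and the kernel of $F\to Q'$ is $N'=N^{(D+1)}$. The image of $N$ in $Q'$ is $\pi\rho(N)$. Since $\varphi\rho(N')\subseteq\widetilde W$, each $x\in\widetilde V$ gives a homomorphism $\eps_x:N'\to\Fp$. Define
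\[
V'=\{x\in\widetilde V:\eps_x\text{ is nonzero on }N'\},
\]
and let $\Gamma'$ be the subgraph of $\widetilde\Gamma$ induced on $V'$.

If $f\in F$ has image $q\in Q'$, then $\eps_{qx}(fhf^{-1})=\eps_x(h)$ for all $h\in N'$. So $V'$ is $Q'$-invariant. Sending the vertices outside $V'$ to $1$ therefore defines a homomorphism
\[
\widetilde W\rtimes Q'\longrightarrow W(\Gamma')\rtimes Q'.
\]
Let $\rho'$ be its composite with $\varphi\rho$. The element $w'(f)$ is obtained from $\widetilde{w(f)}$ by deleting the letters outside $V'$. In particular $w'(f)\in V'\cup\{1\}$ for the generators of $F$. Thus $(\Gamma',Q',\rho')$ is a system, and it satisfies (A2) by construction.

By \eqref{fox}, the homomorphism $N'\to N^{(D+1)}/N^{(D+2)}$ factors through $(\eps_x)_x:N'\to\Fp^{V'}$. Together with \eqref{rank}, this gives
\begin{equation}\label{span}
\dim\operatorname{span}\{\eps_x:x\in V'\}\geq2r'\qquad\text{in }\Hom(N',\Fp).
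\end{equation}
In particular $V'$ is not empty.

Next we find two distant vertices in $V'$. An element of $N'$ is a product of the chosen generators of $N$. By \eqref{letters}, its image in $\widetilde W$ is a product of $\pi\rho(N)$-translates of vertices
\begin{equation}\label{short}
(\pi(a)P_v,v),\qquad a\in W\text{ a positive word of length at most }L.
\end{equation}
Every element of $V'$ is therefore such a translate. As $V'$ is invariant, it contains a vertex $y$ of the form \eqref{short}, and it contains $z=\pi\rho(g)\,y$.

Suppose that $y$ and $z$ are at distance at most two in $\widetilde\Gamma$. Applying \eqref{adjacent} twice gives
\[
\pi\rho(g)\in\pi(a)\,P_vP_{T_1}P_uP_{T_2}P_v\,\pi(a)^{-1}
\]
for some $u\in V$ and $T_1,T_2\subsetneq V$. Stars and singletons are proper subsets of $V$. So $\pi\rho(g)$ lies in a product of $2L+5$ groups $P_T$ with $T\subsetneq V$, contrary to the choice of $g$.

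Hence $y$ and $z$ are opposite and have no common neighbour. It follows that every vertex of $\Gamma'$ is opposite to $y$ or to $z$. This proves (A1). By \eqref{span}, for one of $y$ and $z$ the homomorphisms $\eps_x$ with $x$ opposite to it span a space of dimension at least $r'$. This proves (A3), so the new system is $r'$-admissible.

It remains to verify (i)--(iii). The map $\rho'$ factors through $\rho$. Every $\eps_v$ with $v\in V$ vanishes on $N'\subseteq N^{(2)}$ and is nonzero on $N$. This gives (i). For $T\subsetneq V$, Lemma~\ref{phi}(i) gives $E_T\subseteq E'_C$ for the possibly empty clique $C=\beta(1,T)\cap V'$. Then $\rho'(E_T)$ lies in the finite set $W'_C\,Q'$. This gives (ii).

Finally let $U\in\mathcal U$. Let $Y_0\subseteq\widetilde V$ be the set of letters which occur in \eqref{letters} for the chosen generators of $U$, and put $Y=\pi\rho(U)Y_0$. Then $|Y_0|\leq2kL$ and
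\[
\varphi\rho(U)\subseteq\widetilde W_Y\rtimes\pi\rho(U).
\]
So $U\subseteq E'_{T'}$ for $T'=Y\cap V'$, and we must show that $V'\not\subseteq Y$.

The span of $\pi\rho(U)$ in $\M/\M_{>D}$ is a unital algebra generated by at most $k$ elements without constant term. Its dimension is at most $1+k+\cdots+k^D\leq(D+1)k^D$. Hence $\kappa(Y)$ spans a space of dimension at most $2kL(D+1)k^D$. On the other hand, $\kappa(V')$ contains $[h]\kappa(y)$ for all $h\in N$. By Lemma~\ref{growth} and \eqref{count}, it spans a space of strictly larger dimension. This proves (iii).
\end{proof}

\section{The limit group and its colourings}
We define systems $(\Gamma_n,Q_n,\rho_n)$ for $n\geq1$, the $n$th being $(n^2+1)$-admissible. Their associated objects are denoted by $V_n$, $W_n$, $w_n$, $N_n$ and $E_{n,T}$. The first system is that of Example~\ref{initial}.

Enumerate $F$ as $\gamma_1,\gamma_2,\ldots$. Given the $n$th system, choose a finite generating set $S_n$ of $N_n$ which contains $\gamma_n^{|Q_n|}$. Let $\mathcal U$ consist of the subgroups generated by at most $n$ elements of $S_n$. The next system is obtained from Proposition~\ref{step} with $k=n$ and $r'=(n+1)^2+1$. Put
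\[
K=\bigcap_{n\geq1}N_n,\qquad G=F/K,\qquad G_n=N_n/K.
\]
From now on $G$ denotes this group, with the word metric given by the generators of $F$.

For $m\geq n$ we have $\ker\rho_n\subseteq\ker\rho_m\subseteq N_m$. Hence $\ker\rho_n\subseteq K$ for every $n$, and Proposition~\ref{step}(ii) shows that
\begin{equation}\label{finite-image}
E_{n,T}\text{ has finite image in }G\qquad(n\geq1,\ T\subsetneq V_n).
\end{equation}

\begin{proposition}\label{limit}
The group $G$ is an infinite residually finite $p$-group generated by three elements of order $p$. The subgroup $G_n$ is normal of $p$-power index. It has a finite generating set in which any $n$ elements generate a finite $p$-group.
\end{proposition}
\begin{proof}
The subgroups $G_n$ decrease strictly, have trivial intersection, and satisfy $G/G_n\cong Q_n$. So $G$ is infinite and residually finite. Each finite subgroup of $G$ embeds in some $Q_n$ and is therefore a $p$-group.

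By Proposition~\ref{step}(iii), a subgroup generated by at most $n$ elements of $S_n$ lies in some $E_{n+1,T}$ with $T\subsetneq V_{n+1}$. Its image in $G$ is finite by \eqref{finite-image}. This applies in particular to the cyclic group generated by $\gamma_n^{|Q_n|}$, so every element of $G$ has finite order.

The $p$th powers of the generators of $F$ lie in $\ker\rho_1$. The generators themselves lie outside $N_2$, because every $\eps_v$ with $v\in V_1$ vanishes on $N_2$. So their images have order $p$.
\end{proof}

\begin{proposition}\label{colouring}
For every $s\geq1$ there are $m\geq1$ and a colouring of $G$ with two colours, constant on the cosets of $G_m$, whose $s$-components have uniformly bounded diameter. Consequently $\asdim G=1$.
\end{proposition}
\begin{proof}
Let $F(s)$ be the finite set of elements of length at most $s$ in $F$. By \eqref{cocycle} and the definition of a system, $w_n(f)$ is a product of at most $s$ elements of $V_n^{\pm1}$ for $f\in F(s)$. Thus $F(s)\subseteq E_{n,T}$ for a set $T$ with at most $s|F(s)|$ elements. Since $|V_n|>n^2$, this set is proper when $n$ is large. Fix such an $n$ and put $m=n+1$. Proposition~\ref{step}(ii) supplies a clique $C$ of $\Gamma_m$ with
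\begin{equation}\label{ball}
w_m(f)\in(W_m)_C\qquad(f\in F(s)).
\end{equation}

Choose opposite vertices $y,z\in V_m$. Let $g\in G$ have image $q\in Q_m$. Colour $g$ red if $y\notin qC$, and blue otherwise. In the second case $z\notin qC$, because $qC$ is a clique.

Let $g_0,\ldots,g_t$ be red elements with consecutive distances at most $s$, and let $q_i\in Q_m$ be the image of $g_i$. Choose $f_i\in F(s)$ representing $g_{i-1}^{-1}g_i$, and put $f=f_1\cdots f_t$. By \eqref{cocycle},
\[
q_0\bigl(w_m(f)\bigr)=q_0\bigl(w_m(f_1)\bigr)\,q_1\bigl(w_m(f_2)\bigr)\cdots q_{t-1}\bigl(w_m(f_t)\bigr).
\]
By \eqref{ball}, the $i$th factor is a word in $q_{i-1}C$, and this set omits $y$. Hence $f\in E_{m,T}$ for $T=V_m\setminus\{q_0^{-1}y\}$. For blue elements the same argument applies with $z$ in place of $y$.

Thus, if $g$ and $g'$ lie in the same $s$-component, then $g^{-1}g'$ belongs to the image of $\bigcup_{T\subsetneq V_m}E_{m,T}$. This image is finite by \eqref{finite-image}, which gives the uniform bound. So $\asdim G\leq1$. Equality holds because $G$ is finitely generated and infinite.
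\end{proof}

\section{A characteristic module}
Let $B_n$ be the $\Z G$-module of functions $G\to\Z$ which are constant on the cosets of $G_n$, and put
\[
B=\bigcup_{n\geq1}B_n.
\]
We have $B_1=\Z$ and $B_n\cong\Z[G/G_n]$. Each $B_{n+1}/B_n$ is free abelian, so $B$ is free abelian. The inclusion $\Z\to B$ of the constant functions is $G$-linear, and evaluation at $1$ splits it over $\Z$.

\begin{proposition}\label{flat}
One has $\fd_{\Z G}B\leq1$ and $\pd_{\Z G}B\leq2$.
\end{proposition}
\begin{proof}
Let $C_\bullet$ be the standard free resolution of $\Z$, with $C_j=\Z[G^{j+1}]$. Let $C^s_\bullet$ be the subcomplex spanned by the tuples of diameter at most $s$. Its terms are also free $\Z G$-modules. Fix $s$. We claim that, for all large $n$, the inclusion $C^s_\bullet\to C_\bullet$ is $\Z G_n$-homotopic to a map which vanishes in degrees at least two.

Take the colouring and the integer $m$ of Proposition~\ref{colouring}, and let $b$ bound the diameters of the $s$-components. Let $n\geq m$ be so large that $G_n$ contains no nontrivial element of length at most $b$. Form the bipartite graph $\Theta$ whose vertices are the $s$-components, a red and a blue component being joined when their distance is at most $s$. The group $G_n$ acts on $\Theta$ and preserves the colours. If $g\in G_n$ stabilizes the component of $x\in G$, then $x^{-1}gx\in G_n$ has length at most $b$, so $g=1$. Hence the simplicial chain complex $C_\bullet(\Theta)$ consists of free $\Z G_n$-modules, in degrees $0$ and $1$.

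A subset of $G$ of diameter at most $s$ meets at most one component of each colour. Sending each element to its component therefore defines a $\Z G_n$-chain map $C^s_\bullet\to C_\bullet(\Theta)$ which preserves augmentations. By the comparison theorem there is such a map $C_\bullet(\Theta)\to C_\bullet$ as well, and the composite is homotopic to the inclusion. This proves the claim.

Now let $M$ be a $\Z G$-module, regarded also as a right module by inversion. Since $B$ is free abelian, $\Tor_j^{\Z G}(M,B)$ is the $j$th homology of the complex of coinvariants
\[
(M\otimes B\otimes C_\bullet)_G=\varinjlim_{n,s}\,(M\otimes B_n\otimes C^s_\bullet)_G.
\]
Every homology class is represented by a cycle at some stage $(n,s)$, and we may increase $n$ while keeping $s$ fixed. As $B_n\cong\Z[G/G_n]$, the map $(M\otimes B_n\otimes C^s_\bullet)_G\to(M\otimes B_n\otimes C_\bullet)_G$ is isomorphic to
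\[
(M\otimes C^s_\bullet)_{G_n}\longrightarrow(M\otimes C_\bullet)_{G_n}.
\]
For large $n$, the claim shows that this is zero on homology in degrees $j\geq2$. Hence $\fd_{\Z G}B\leq1$. The ring $\Z G$ is countable, so Proposition~\ref{facts}(ii) gives $\pd_{\Z G}B\leq2$.
\end{proof}

The passage from such a module to arbitrary coefficients is known; compare \cite{CK} and the proof of \cite[Theorem 8.2]{ZD}. We include it because we do not assume $\silp(R)=\spli(R)$.

\begin{lemma}\label{coefficients}
Let $H$ be a group, and let $\Lambda$ be a $\Z$-free $\Z H$-module with a $\Z$-split $H$-linear monomorphism $\Z\to\Lambda$. If $\pd_{\Z H}\Lambda\leq q$, then for every ring $R$,
\[
\silp(RH)\leq\silp(R)+q,\qquad\spli(RH)\leq\spli(R)+q.
\]
\end{lemma}
\begin{proof}
Take a projective resolution $L_\bullet\to\Lambda$ of length at most $q$. It splits over $\Z$. Let $M$ be an $RH$-module, and use diagonal actions. Then $L_i\otimes M$ is a summand of a sum of copies of $RH\otimes_RM$, and $\Hom_\Z(L_i,M)$ is a summand of a product of copies of $\Hom_R(RH,M)$. Dimension shifting gives
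\[
\pd_{RH}(\Lambda\otimes M)\leq\pd_RM+q,\qquad
\id_{RH}\Hom_\Z(\Lambda,M)\leq\id_RM+q.
\]
The map $\Z\to\Lambda$ induces a monomorphism $M\to\Lambda\otimes M$ and an epimorphism $\Hom_\Z(\Lambda,M)\to M$. If $M$ is injective, the first map splits and $M$ is injective over $R$. If $M$ is projective, the second map splits and $M$ is projective over $R$. Both inequalities follow.
\end{proof}

\section{Fixed points and the main theorem}
The last ingredient is a homological form of Helly's theorem, used for the same purpose in \cite{ABJLMS}.

\begin{lemma}\label{helly}
Let $X$ be an $\Fp$-acyclic CW-complex of finite dimension $d$. Suppose that, in a finite family of subcomplexes, every intersection of at most $d+1$ members is $\Fp$-acyclic. Then the intersection of the whole family is $\Fp$-acyclic.
\end{lemma}
\begin{proof}
We use reduced homology with coefficients in $\Fp$, so that the empty set has homology in degree $-1$. Since $X$ has no nonzero reduced $d$-cycles, every subcomplex has zero homology in degrees at least $d$.

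Argue by induction on the size of the family. Let $Y_0,\ldots,Y_m$ be its members, where $m\geq d+1$, and assume that all proper subfamilies have acyclic intersection. The Mayer--Vietoris sequence of augmented cellular chain complexes
\[
0\longrightarrow\widetilde C\Bigl(\bigcap_iY_i\Bigr)\longrightarrow\cdots\longrightarrow
\bigoplus_{i<j}\widetilde C(Y_i\cap Y_j)\longrightarrow\bigoplus_i\widetilde C(Y_i)
\longrightarrow\widetilde C\Bigl(\bigcup_iY_i\Bigr)\longrightarrow0
\]
is exact, and its $m$ inner terms are acyclic. Hence $\widetilde H_j(\bigcap_iY_i)\cong\widetilde H_{j+m}(\bigcup_iY_i)$. For $j\geq-1$ we have $j+m\geq d$, so these groups vanish.
\end{proof}

\begin{proof}[Proof of Theorem~\ref{intro-main}]
The group-theoretic assertions are contained in Proposition~\ref{limit}, and (i) is Proposition~\ref{colouring}.

The first two inequalities of (ii) follow from Proposition~\ref{flat} and Lemma~\ref{coefficients}. For the third we use \cite[Lemma 3.1]{ZD}: if a $\Z$-flat $\Z G$-module of finite flat dimension $h$ receives a $\Z$-pure $G$-linear monomorphism from $\Z$, then $\sfli(RG)\leq\sfli(R)+h$. By Proposition~\ref{flat}, this applies to $B$ with $h\leq1$.

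For (iii), let $X$ be an $\Fp$-acyclic $G$-CW-complex of dimension $d$, and put $n=d+1$. Consider the fixed subcomplexes of the generators of $G_n$ given by Proposition~\ref{limit}. An intersection of at most $d+1$ of them is the fixed set of a finite $p$-group, so it is $\Fp$-acyclic by Proposition~\ref{facts}(iii). Lemma~\ref{helly} shows that $X^{G_n}$ is $\Fp$-acyclic. The finite $p$-group $G/G_n$ acts on this complex. A second application of Proposition~\ref{facts}(iii) shows that $X^G$ is $\Fp$-acyclic, and in particular nonempty.
\end{proof}

\begin{corollary}\label{not-lhf}
The group $G$ does not belong to $\LHF$ and has no finite-dimensional model for $\underline EG$, although $\silp(\Z G)=\spli(\Z G)<\infty$.
\end{corollary}
\begin{proof}
An infinite finitely generated group in $\LHF$ acts on a finite-dimensional contractible complex with all stabilizers at a strictly lower level of Kropholler's hierarchy \cite{Kro}. Such an action has no fixed point, and neither does a proper action of an infinite group. Both are excluded by Theorem~\ref{intro-main}(iii). The last assertion follows from Theorem~\ref{intro-main}(ii) and Proposition~\ref{facts}(i).
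\end{proof}

\section{Exact values and direct products}\label{sec-values}
We finish by showing that the constant $2$ in Theorem~\ref{intro-main}(ii) is attained, and by passing to higher dimensions.

\begin{lemma}\label{lower}
For every nonzero ring $R$ one has $\pd_{RG}(R\otimes B)=2$. In particular $\silp(RG)\geq2$.
\end{lemma}
\begin{proof}
The upper bound follows by tensoring a $\Z$-split projective resolution of $B$ with $R$.

Let $M$ be an abelian group, and view $\Z G\otimes M$ as the module of finitely supported functions inside the coinduced module of all functions $G\to M$. A function which is invariant modulo $\Z G\otimes M$ changes its value along only finitely many edges of the Cayley graph. By Proposition~\ref{facts}(iv), it is constant outside a finite set. The long exact cohomology sequence now gives $H^1(G,\Z G\otimes M)=0$. Also $H^0(G,\Z G\otimes M)=0$, because $G$ is infinite.

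Thus $H^0(G,-)$ and $H^1(G,-)$ vanish on projective $RG$-modules, and $H^0(G,-)$ vanishes on $RG$-modules of projective dimension at most one. But $R\otimes B$ contains the nonzero invariant element $1\otimes1$. The last assertion follows from Proposition~\ref{facts}(i).
\end{proof}

\begin{corollary}\label{values}
If $k$ is a nonzero commutative Noetherian Gorenstein ring of finite Krull dimension $d$, then
\[
\silp(kG)=\spli(kG)=d+2.
\]
The common value is thus $2$ over every field and $3$ over $\Z$.
\end{corollary}
\begin{proof}
We have $\silp(k)=\spli(k)=d$. By Theorem~\ref{intro-main}(ii) and Proposition~\ref{facts}(i), the two invariants of $kG$ coincide and are at most $d+2$.

Central localization does not increase $\silp$ \cite[Lemma 2.3]{ZD}. For the lower bound we may therefore assume that $k$ is local of dimension $d$. Let $\bar k$ be its quotient by a regular sequence of length $d$. By Lemma~\ref{lower}, $\bar k\otimes B$ has projective dimension $2$ over $\bar kG$. The first change of rings theorem \cite[Theorem 4.3.3]{Weibel}, applied $d$ times, shows that its projective dimension over $kG$ is $d+2$. Hence $\silp(kG)\geq\FPD(kG)\geq d+2$.
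\end{proof}

\begin{corollary}\label{products}
For every $d\geq1$, the group $G^d$ is a finitely generated residually finite $p$-group with $\asdim G^d=d$. For every ring $R$,
\[
\silp(R[G^d])\leq\silp(R)+d+1,\qquad\spli(R[G^d])\leq\spli(R)+d+1.
\]
\end{corollary}
\begin{proof}
Asymptotic dimension is subadditive on products and monotone on subspaces \cite{BD}. The group $G$ contains a bi-infinite geodesic, so $G^d$ contains an isometric copy of the metric space $\Z^d$. Hence $\asdim G^d=d$.

The $d$th tensor power of a flat resolution of $B$ of length one is a flat resolution of $B^{\otimes d}$ over $\Z[G^d]$ of length $d$. By Proposition~\ref{facts}(ii), $B^{\otimes d}$ has projective dimension at most $d+1$. Now apply Lemma~\ref{coefficients}.
\end{proof}

\begin{example}
The increment in Corollary~\ref{values} need not be $2$ for other coefficients. Let $R$ be the rational group algebra of $\bigoplus_{j\geq1}C_2$. It is countable and von Neumann regular, and $\silp(R)=\spli(R)=1$ \cite[Example 8.4]{ZD}. Theorem~\ref{intro-main}(ii) shows that $\silp(RG)$ is finite and that $\sfli(RG)\leq1$. Proposition~\ref{facts}(ii) then gives $\spli(RG)\leq2$. By Proposition~\ref{facts}(i) and Lemma~\ref{lower},
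\[
\silp(RG)=\spli(RG)=2=\silp(R)+1.
\]
\end{example}

\begin{remark}
The bounded pieces in Proposition~\ref{colouring} come from finite subgroups, so torsion is essential to our method. We do not decide whether a torsion-free group $H$ with $\silp(\Z H)<\infty$ has finite cohomological dimension. Nor do we decide whether the hypothesis of \eqref{intro-ZD} holds for every commutative ring.
\end{remark}

\begin{thebibliography}{99}
\bibitem{Agol} I. Agol, The virtual Haken conjecture, with an appendix by I. Agol, D. Groves and J. Manning, \emph{Doc. Math.} 18 (2013), 1045--1087.
\bibitem{ABJLMS} G. Arzhantseva, M. R. Bridson, T. Januszkiewicz, I. J. Leary, A. Minasyan and J. \'Swi\k{a}tkowski, Infinite groups with fixed point properties, \emph{Geom. Topol.} 13 (2009), 1229--1263.
\bibitem{BDT} A. Bahlekeh, F. Dembegioti and O. Talelli, Gorenstein dimension and proper actions, \emph{Bull. Lond. Math. Soc.} 41 (2009), 859--871.
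\bibitem{BD} G. Bell and A. Dranishnikov, Asymptotic dimension, \emph{Topology Appl.} 155 (2008), 1265--1296.
\bibitem{Brown} K. S. Brown, \emph{Cohomology of Groups}, Springer, 1982.
\bibitem{CD} X. Chen and H. Ding, Rings with unequal silp--spli, arXiv:2611.17132.
\bibitem{CK} J. Cornick and P. H. Kropholler, Homological finiteness conditions for modules over group algebras, \emph{J. London Math. Soc.} (2) 58 (1998), 49--62.
\bibitem{DE} G. Dalezios and I. Emmanouil, Homological dimension based on a class of Gorenstein flat modules, \emph{C. R. Math. Acad. Sci. Paris} 361 (2023), 1429--1448.
\bibitem{Emm} I. Emmanouil, On certain cohomological invariants of groups, \emph{Adv. Math.} 225 (2010), 3446--3462.
\bibitem{EGR} I. Emmanouil, K. Golfis and W. Ren, Gorenstein dimensions and Hirsch length of groups, arXiv:2608.22386.
\bibitem{EJZ} M. Ershov and A. Jaikin-Zapirain, Groups of positive weighted deficiency and their applications, \emph{J. Reine Angew. Math.} 677 (2013), 71--134.
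\bibitem{FW} K. Fujiwara and K. Whyte, A note on spaces of asymptotic dimension one, \emph{Algebr. Geom. Topol.} 7 (2007), 1063--1070.
\bibitem{GG} T. V. Gedrich and K. W. Gruenberg, Complete cohomological functors on groups, \emph{Topology Appl.} 25 (1987), 203--223.
\bibitem{Gen} T. Gentimis, Asymptotic dimension of finitely presented groups, \emph{Proc. Amer. Math. Soc.} 136 (2008), 4103--4110.
\bibitem{Golod} E. S. Golod, On nil-algebras and finitely approximable $p$-groups, \emph{Izv. Akad. Nauk SSSR Ser. Mat.} 28 (1964), 273--276.
\bibitem{GP} J. O. G\'omez and L. Pol, Descent and finite permutation resolutions for discrete groups, arXiv:2605.31384.
\bibitem{Gro} M. Gromov, \emph{Asymptotic Invariants of Infinite Groups}, London Math. Soc. Lecture Note Ser. 182, Cambridge Univ. Press, 1993.
\bibitem{GJ} L. Gruson and C. U. Jensen, Dimensions cohomologiques reli\'ees aux foncteurs $\varprojlim^{(i)}$, in: Lecture Notes in Math. 867, Springer, 1981, 234--294.
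\bibitem{Jen} S. A. Jennings, The structure of the group ring of a $p$-group over a modular field, \emph{Trans. Amer. Math. Soc.} 50 (1941), 175--185.
\bibitem{Kro} P. H. Kropholler, On groups of type $(FP)_\infty$, \emph{J. Pure Appl. Algebra} 90 (1993), 55--67.
\bibitem{KM} P. H. Kropholler and G. Mislin, Groups acting on finite dimensional spaces with finite stabilizers, \emph{Comment. Math. Helv.} 73 (1998), 122--136.
\bibitem{Mar} A. Margolis, Coarse homological invariants of metric spaces, preprint, 2024.
\bibitem{OO} A. Yu. Olshanskii and D. V. Osin, Large groups and their periodic quotients, \emph{Proc. Amer. Math. Soc.} 136 (2008), 753--759.
\bibitem{Osa} D. Osajda, A construction of hyperbolic Coxeter groups, \emph{Comment. Math. Helv.} 88 (2013), 353--367.
\bibitem{Smith} J. Smith, The asymptotic dimension of the first Grigorchuk group is infinity, \emph{Rev. Mat. Complut.} 20 (2007), 119--121.
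\bibitem{Sta} J. Stallings, \emph{Group Theory and Three-Dimensional Manifolds}, Yale Univ. Press, 1971.
\bibitem{Tal} O. Talelli, On groups of type $\Phi$, \emph{Arch. Math.} 89 (2007), 24--32.
\bibitem{Weibel} C. A. Weibel, \emph{An Introduction to Homological Algebra}, Cambridge Univ. Press, 1994.
\bibitem{Wise} D. T. Wise, \emph{The Structure of Groups with a Quasiconvex Hierarchy}, Princeton Univ. Press, 2021.
\bibitem{ZD} X. Zhang and G. Dai, The silp--spli equality for group rings, arXiv:2610.34406.
\end{thebibliography}
\end{document}
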